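# The sharp logarithmic threshold for uniqueness and Bernoullicity of one-dimensional Gibbs states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hulse proved that a shift-invariant interaction on $\mathbb Z$ whose tail at distance $n$ is at most $\beta/n$ has a unique Gibbs state, which is Bernoulli, provided $\beta<1/2$. We prove this for all $\beta\le1$, which is optimal, and we obtain the weak Bernoulli property. No monotonicity, symmetry or two-body structure is assumed. We also show that a continuous potential whose Bowen distortion is at most $b\log n$, with $b<1$, has a unique equilibrium state, which is Bernoulli. This threshold is optimal too.

## 1. Introduction

Let $A$ be a finite set, $\Omega=A^{\mathbb Z}$, and let $T$ be the shift. All specifications $\gamma$ in this paper are positive, continuous and $T$-invariant. We write $\gamma_\Lambda^z$ for the law on $A^\Lambda$ with boundary condition $z$, and $\gamma^z_n=\gamma^z_{[0,n)}$.

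A positive function $f$ on $\Omega$ is a *weight* for $\gamma$ if $\gamma_1^x(s)$ is proportional, as a function of $s$, to $f(x_{<0}\,s\,x_{>0})$. Put $r_\Lambda(f)=\sup\{f(x)/f(y):x_\Lambda=y_\Lambda\}$. For a $T$-invariant interaction $\Phi$, put
$$\tau_n=\sum_{\Lambda\ni0,\ \max\Lambda\ge n}\operatorname{osc}\Phi_\Lambda,\qquad \operatorname{osc}=\sup-\inf .$$
For $\varphi\in C(\Omega)$, put $S_n\varphi=\sum_{0\le i<n}\varphi\circ T^i$ and define the *Bowen distortion*
$$B_n=\max_{1\le j\le n}\ \sup\{S_j\varphi(x)-S_j\varphi(y):x_{[0,j)}=y_{[0,j)}\}.$$

### Previous results

Hulse [Hu, Theorems 1.1 and 5.1], building on Berbee [Be] and Johansson, Öberg and Pollicott [JOP], proved that the Gibbs state is unique and Bernoulli under hypotheses which require, for a weight $f$ and some $0<\alpha\le1$,
$$\prod_{i=0}^n r_{(-\infty,i]}(f)=O(n^{1-\alpha}),\qquad \sum_{i=2^n}^{2^{n+1}}\bigl(\log r_{[-i,\infty)}(f)\bigr)^{2\alpha}\to0. \tag{1.1}$$
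His condition for interactions [Hu, Theorem 1.2] is $\tau_n\le\beta/n+a_n$, with $\beta<1/2$ and $\sum a_n<\infty$. For $\tau_n\le 1/(2n)$ he obtains only uniqueness of the invariant Gibbs state.

The exact threshold was known for ferromagnetic Ising and Potts models with inverse-square couplings. Aizenman, Chayes, Chayes and Newman [ACCN] showed that the spontaneous magnetisation $M$ satisfies $M=0$ or $\beta M^2\ge1$. Imbrie and Newman [IN] showed that $M>0$ can occur for every $\beta>1$. These proofs use the random-cluster representation.

For general potentials, Bowen [Bo] proved uniqueness of the equilibrium state when $B_n$ is bounded. Pavlov [P] proved uniqueness and the K-property when $\liminf B_n/\log n=0$. Both results apply beyond full shifts.

### New results

For $n\ge0$ let
$$\delta_n=\frac12\sup\Bigl\{\log\frac{\gamma_1^x(s)\,\gamma_1^y(t)}{\gamma_1^x(t)\,\gamma_1^y(s)}:\ s,t\in A,\ x=y\text{ on }(-\infty,n]\Bigr\},\qquad V_n=\sum_{0\le j<n}\delta_j .$$
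Define $\delta_n^-$ in the same way, with $[-n,\infty)$ in place of $(-\infty,n]$. Both sequences decrease to $0$.

Let $d$ be the unnormalised Hamming distance. Let $W(\nu,\nu')$ be the minimum of $\mathbb E\,d(X,X')$ over couplings of $\nu$ and $\nu'$. Put
$$\kappa_\ell=\frac1\ell\max_{z,z'}W(\gamma_\ell^z,\gamma_\ell^{z'}),\qquad \kappa=\inf_{\ell\ge1}\kappa_\ell .$$
Positivity and compactness give $\kappa\le\kappa_1<1$.

**Theorem A.** *Suppose $V_n=O(\log n)$, and let $b=\liminf V_n/\log n$. Assume that $b\le1$ or, more generally, that $b\kappa<1$. Then $\kappa=0$, and:*

1. *There is exactly one $T$-invariant Gibbs state. It is weak Bernoulli, and the mutual information between its past and its future is finite.*
2. *If also $\delta_n^-=O((\log n)^{-c})$ for some $c>0$, there is no other Gibbs state.*

**Corollary 1.** *If some weight satisfies $\prod_{i=0}^n r_{(-\infty,i]}(f)\le n^{1+o(1)}$, there is a unique $T$-invariant Gibbs state, and it is weak Bernoulli. If also $\log r_{[-n,\infty)}(f)=O((\log n)^{-c})$ for some $c>0$, it is the only Gibbs state.*

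Thus the first condition in (1.1) is relaxed to $n^{1+o(1)}$. The second, which forces polynomial decay, is not needed at all for invariant states. For full uniqueness it is replaced by logarithmic decay.

**Corollary 2.** *If $\sum_{j=1}^n\tau_j\le(1+o(1))\log n$, then $\Phi$ has a unique Gibbs state, which is $T$-invariant and weak Bernoulli. In particular, this holds if $\tau_n\le\beta/n+a_n$ with $\beta\le1$ and $\sum a_n<\infty$.*

**Theorem B.** *If $\varphi\in C(\Omega)$ and $\liminf B_n/\log n<1$, then $\varphi$ has a unique equilibrium state, and it is Bernoulli.*

The constant $1$ is optimal in all four statements (Section 7). I do not know whether the extra hypothesis in Theorem A(2) can be omitted.

Theorem A also gives a Thouless-type discontinuity for every specification with $V_n=O(\log n)$: either $\kappa=0$ or $b\kappa\ge1$. For the ferromagnetic Ising model $\kappa=M$, and in that special case the inequality of [ACCN] is stronger.

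### Method

We follow the entropy–energy idea of Thouless [T], rigorous forms of which go back to Simon and Sokal [SS]. A domain wall at scale $n$ costs energy $b\log n$, while its position carries entropy $\log n$.

The entropy is gained only if the wall can be located from the configuration. To prove Bernoullicity we must locate walls between measures that are far apart in $W$ but may have the same local statistics. The main new step, Lemma 4, does this one scale at a time, for pairs that nearly saturate a transport–entropy inequality.

The sequential couplings are those of Marton [M]. The final uniqueness step is in the spirit of Bricmont, Lebowitz and Pfister [BLP]. A recent preprint of Austin [Au], whose text I have not been able to consult, concerns Bernoullicity and differentiability of the pressure. The soft Lemma 3 below is a statement of that kind, and no novelty is claimed for it.

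## 2. Transport preliminaries

We write $H$ for entropy, $D(\cdot\|\cdot)$ for relative entropy and $\mathbf I$ for mutual information. "The optimal coupling" means the $W$-optimal coupling of least Euclidean norm, which is a measurable choice.

Fix $\varphi\in C(\Omega)$, with pressure $P$, and a symbol $o\in A$. The sequence $B_n$ is nondecreasing and $o(n)$, and $B_j\le(1+j/n)B_n$.

For $w\in A^{[0,n)}$, let $U(w)$ be the value of $S_n\varphi$ at $w$ extended by $o$'s. Put $Z_n=\sum_we^{U(w)}$ and $\pi_n(w)=e^{U(w)}/Z_n$. Splitting a word into $j$ words of length $m$ changes the total value of $U$ by at most $jB_m$. Hence
$$\Bigl|\log\frac{\pi_{jm}}{\pi_m^{\otimes j}}\Bigr|\le2jB_m,\qquad|\log Z_m-mP|\le B_m. \tag{2.1}$$
For $\lambda>0$ define
$$a_m(\lambda)=\max_{\nu,\nu'}\bigl\{W(\nu,\nu')-\lambda D(\nu\|\pi_m)-\lambda D(\nu'\|\pi_m)\bigr\}\in[0,m].$$

Fix $m$ and $\lambda$, and write $a=a_m(\lambda)$. A *cell* is an interval $[im,(i+1)m)$. If $I$ is a finite union of cells, $\#I$ is its number of cells. A *pair* on $I$ is a pair $p=(\nu,\nu')$ of laws on $A^I$, and $p_J$ is its pair of marginals on $J\subset I$.

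Put $W(p)=W(\nu,\nu')$ and $H(p)=H(\nu)+H(\nu')$. Let $D(p)$ be the sum of the relative entropies of $\nu$ and $\nu'$ with respect to $\pi_m^{\otimes\#I}$. The *slack* of $p$ is
$$R(p)=a\,\#I+\lambda D(p)-W(p).$$

A *sequential coupling* of $p$ along an ordered partition $I_1,\dots,I_s$ of $I$ generates $(X,X')$ one part at a time. Given the earlier parts, $(X_{I_i},X'_{I_i})$ is drawn from some coupling of the pair $p_i$ of conditional laws on $I_i$,
$$p_i=\bigl(\nu(\,\cdot\mid X_{I_1\cup\dots\cup I_{i-1}}),\ \nu'(\,\cdot\mid X'_{I_1\cup\dots\cup I_{i-1}})\bigr).$$
Whichever couplings are used, $X\sim\nu$ and $X'\sim\nu'$. When the parts are unions of cells, the chain rule gives
$$\sum_i\mathbb EH(p_i)=H(p),\qquad\sum_i\mathbb ED(p_i)=D(p). \tag{2.2}$$
The coupling is *greedy* if the optimal coupling is used on every part.

**Lemma 1.** *Let $p$ be a pair on $I$. All subsets below are unions of cells.*

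(a) *In a greedy coupling, $\sum_i\mathbb ER(p_i)\le R(p)$.*

(b) *For $J\subset I$, we have $0\le R(p_J)\le R(p)$.*

(c) *Let $(X,X')$ be the optimal coupling of $p$, and let $d_e$ be the number of disagreements in the cell $e$. For any numbers $w(e)\ge0$,*
$$\mathbb E\sum_ew(e)d_e\le a\sum_ew(e)+\lambda D(p)\max_ew(e).$$

(d) *The overlap $\omega(p)=\sum_x\min(\nu(x),\nu'(x))$ satisfies $\omega(p)\,a\,\#I\le R(p)+2\lambda$.*

*Proof.* (a) Use (2.2) and $W(p)\le\mathbb E\,d(X,X')=\sum_i\mathbb EW(p_i)$.

(b) On one cell, $R\ge0$ by the definition of $a$. Applying (a) to the partition into cells gives $R\ge0$ in general. Now apply (a) to the partition $J,\ I\setminus J$.

(c) The expected number of disagreements in $J$ is at most $W(p)-W(p_{I\setminus J})$. The greedy coupling along $I\setminus J,\ J$ bounds this by $\mathbb EW(p_2)\le a\,\#J+\lambda D(p)$. Apply this to $J=\{e:w(e)>t\}$ and integrate over $0\le t\le\max w$.

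(d) If $\omega=1$, then $W(p)=0$ and the claim is clear. Otherwise write $\nu=\omega\sigma+(1-\omega)\tilde\nu$ and $\nu'=\omega\sigma+(1-\omega)\tilde\nu'$, with probability measures $\sigma,\tilde\nu,\tilde\nu'$. The entropy of a mixture of two laws exceeds the average of their entropies by at most $\log2$. Hence $\tilde p=(\tilde\nu,\tilde\nu')$ satisfies $(1-\omega)D(\tilde p)\le D(p)+2\log2$. Since $R(\tilde p)\ge0$,
$$W(p)\le(1-\omega)W(\tilde p)\le(1-\omega)a\,\#I+\lambda D(p)+2\lambda.\qquad\square$$

**Lemma 2.** *The limit $\psi(\lambda)=\lim_m a_m(\lambda)/m$ exists, and*
$$|a_m(\lambda)/m-\psi(\lambda)|\le4\lambda B_m/m. \tag{2.3}$$

*Proof.* The maximum of $W(p)-\lambda D(p)$ over pairs on $j$ cells is $ja_m(\lambda)$. The upper bound is Lemma 1(b), and product measures attain it. By (2.1), $|a_{jm}(\lambda)-ja_m(\lambda)|\le4\lambda jB_m$. Comparing $m$ and $m'$ through $mm'$ shows that $a_m(\lambda)/m$ is a Cauchy sequence. Letting $j\to\infty$ gives (2.3). $\square$

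In particular, for all laws $\nu,\nu'$ on $A^n$,
$$W(\nu,\nu')\le n\psi(\lambda)+\lambda\bigl(4B_n+D(\nu\|\pi_n)+D(\nu'\|\pi_n)\bigr). \tag{2.4}$$
The function $\psi$ is nonnegative and nonincreasing. Put $\theta=\lim_{\lambda\to\infty}\psi(\lambda)$.

**Lemma 3.** *If $\theta=0$, then $\varphi$ has a unique equilibrium state, and it is Bernoulli.*

*Proof.* Equilibrium states exist, by upper semicontinuity of entropy. Let $\mu$ be one. Let $\mu_n$ be its marginal on $[0,n)$, and let $\mu_n^z$ be the conditional law on $[0,n)$ given $z_{<0}$. By (2.1) and $h(\mu)+\int\varphi\,d\mu=P$,
$$\int D(\mu_n^z\|\pi_n)\,d\mu(z)=-nh(\mu)-\int U\,d\mu_n+\log Z_n\le2B_n. \tag{2.5}$$
Apply (2.4), letting first $n\to\infty$ and then $\lambda\to\infty$. This gives $\int W(\mu_n^z,\pi_n)\,d\mu=o(n)$. By convexity, $W(\mu_n,\pi_n)=o(n)$.

Any two equilibrium states are therefore at $\bar d$-distance zero, so they are equal. Also $\int W(\mu_n^z,\mu_n)\,d\mu=o(n)$. This is the very weak Bernoulli property, which implies isomorphism with a Bernoulli shift [O]. $\square$

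## 3. The entropy gained by splicing

Keep $m$ and $\lambda$ fixed, and assume $a>0$. Fix an integer $K\ge9$ and a divisor $\ell$ of $m$.

### One cut

Let $p$ be a pair on an interval $I$ of $K^r$ cells. Repeated division into $K$ equal parts defines the *$K$-adic* subintervals of $I$. They form $r+1$ generations, from $I$ itself down to single cells.

Choose a *cut cell* $c$ uniformly in $I$. Partition $I$ into $c$ and the maximal $K$-adic intervals not containing $c$, ordered from left to right. Given $c$, generate $(X,X')$ sequentially along this partition:

- On each part other than $c$, use the optimal coupling.
- On $c$, use the greedy coupling along consecutive blocks of $\ell$ sites, from left to right.

Let $(Y,Y')$ be obtained by exchanging $X$ and $X'$ to the right of $c$. Put
$$G(p)=H(Y)+H(Y')-H(p),\qquad\xi(p)=\frac{R(p)}{a\,\#I}+\frac{2\lambda}a .$$

**Lemma 4.** $G(p)\ge2r\bigl(\log(K/3)-\xi(p)K^2\log K\bigr)$.

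*Proof.* We use induction on $r$. If $r=0$, then $(Y,Y')=(X,X')$ and $G(p)=0$.

Let $r\ge1$. Let $I_1,\dots,I_K$ be the $K$ equal subintervals of $I$, and let $J$ be the index with $c\in I_J$. Let $p_i$ be the pair of conditional laws on $I_i$ given the coordinates to its left.

*Step 1: the slack is inherited.* Given $J=j$, the intervals $I_1,\dots,I_{j-1}$ are coupled greedily, independently of the position of $c$ in $I_j$. So $p_j$ has the same law as in the greedy coupling along $I_1,\dots,I_K$. Lemma 1(a) gives $\mathbb ER(p_J)\le R(p)/K$, that is,
$$\mathbb E\,\xi(p_J)\le\xi(p). \tag{3.1}$$

*Step 2: a recursion for $G$.* Condition on $J=j$, and expand the entropies of $Y$ and $Y'$ by the chain rule along $I_1,\dots,I_K$. In the $i$-th terms, condition further on both $X$ and $X'$ to the left of $I_i$, and also on $c$ if $i>j$. These data determine $Y$ and $Y'$ to the left of $I_i$, so the terms can only decrease.

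For $i\ne j$, the two resulting terms add up to $\mathbb E[H(p_i)\mid J=j]$. On $I_j$, the conditional construction is the one-cut construction for $p_j$. So the two terms with $i=j$ add up to $\mathbb E[H(p_j)+G(p_j)\mid J=j]$. By (2.2),
$$G(p)\ge\mathbf I(Y;J)+\mathbf I(Y';J)+\mathbb E\,G(p_J). \tag{3.2}$$

*Step 3: locating the cut.* Let $E_i=\{x\in A^{I_i}:\nu_{I_i}(x)>\nu'_{I_i}(x)\}$. By Lemma 1(b) and (d),
$$\nu_{I_i}(E_i^c)+\nu'_{I_i}(E_i)=\omega(p_{I_i})\le K\xi(p).$$
Given $J$, the word $Y_{I_i}$ has law $\nu_{I_i}$ for $i<J$ and law $\nu'_{I_i}$ for $i>J$. Let $\hat J$ be the number of indices $i$ with $Y_{I_i}\in E_i$. By a union bound, $J\in\{\hat J,\hat J+1\}$ with probability at least $1-K^2\xi(p)$.

Revealing whether $J=\hat J$, $J=\hat J+1$, or neither, gives
$$H(J\mid Y)\le\log3+K^2\xi(p)\log K.$$
Hence $\mathbf I(Y;J)\ge\log(K/3)-\xi(p)K^2\log K$. The same bound holds for $Y'$, using the sets $E_i^c$. Now (3.1), (3.2) and the induction hypothesis complete the proof. $\square$

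### Many cuts

Let $k=K^r$ and $N=Lkm$. Divide $[0,N)$ into consecutive *superblocks* $I_1,\dots,I_L$ of $k$ cells each, and let $p$ be a pair on $[0,N)$.

Independently for each superblock, with probability $1/2$ choose no cut cell, and otherwise choose one cut cell uniformly. Call the set of cut cells the *skeleton*. Each cell belongs to it with probability $1/(2k)$.

Generate $(X,X')$ sequentially along the superblocks. Use the optimal coupling on superblocks with no cut cell, and the one-cut coupling on the others. Given the skeleton, we still have $X\sim\nu$ and $X'\sim\nu'$.

Cutting just after each cut cell divides $[0,N)$ into nonempty *pieces* $\Pi_1,\dots,\Pi_s$. Let $(Y,Y')$ equal $(X,X')$ on odd pieces and $(X',X)$ on even pieces.

**Lemma 5.** *We have*
$$H(Y)+H(Y')-H(p)\ge Lr\bigl(\log(K/3)-\bar\xi K^2\log K\bigr),\qquad \bar\xi=\frac ma\Bigl(\frac{2R(p)}N+\frac1k+\frac{2\lambda}m\Bigr).$$

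*Proof.* Let $\mathcal F_i$ be generated by the restrictions of $X$, $X'$ and the skeleton to the left of $I_i$. The conditional pair $p_i$ is $\mathcal F_i$-measurable, and the skeleton in $I_i$ is independent of $\mathcal F_i$.

Use the chain rule as in Step 2, conditioning the $i$-th terms on $\mathcal F_i$ and on whether $I_i$ has a cut cell. This gives
$$H(Y)+H(Y')\ge H(p)+\tfrac12\sum_i\mathbb E\,G(p_i).$$

If $I_i$ has no cut cell, the conditional expected number of disagreements in $I_i$ is $ak+\lambda D(p_i)-R(p_i)$. If it has one, this number is at most $ak+\lambda D(p_i)+m$. To see this, use the trivial bound $m$ on the cut cell, and use $R\ge0$ and (2.2) on the other parts. Summing over $i$,
$$W(p)\le aLk+\lambda D(p)+\tfrac12Lm-\tfrac12\sum_i\mathbb ER(p_i).$$
Thus $\sum_i\mathbb ER(p_i)\le2R(p)+Lm$, and so $\sum_i\mathbb E\,\xi(p_i)\le L\bar\xi$. Now apply Lemma 4. $\square$

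Define the energy cost of the splice, and a second relative entropy, by
$$\mathcal E=U(X)+U(X')-U(Y)-U(Y'),\qquad D^*(p)=D(\nu\|\pi_N)+D(\nu'\|\pi_N).$$
The laws of $Y$ and $Y'$ have nonnegative relative entropy with respect to $\pi_N$. Adding these two inequalities gives
$$H(Y)+H(Y')-H(p)\le D^*(p)+\mathbb E\,\mathcal E. \tag{3.3}$$
Comparing Birkhoff sums piece by piece gives $\mathcal E\le2\sum_jB_{|\Pi_j|}$. Since $\mathbb Es\le L/2+1$, for every $n\ge1$ we get
$$\mathbb E\,\mathcal E\le B_n\,(L+2+2N/n). \tag{3.4}$$

## 4. The energy cost for a specification

For a specification, only the sites where $X$ and $X'$ disagree contribute to $\mathcal E$. This improvement of (3.4) is what lets us reach $b=1$.

### Cross ratios

For $\Lambda=[t,q]$, $w,w'\in A^\Lambda$ and $z,z'\in\Omega$, we claim that
$$\Bigl|\log\frac{\gamma_\Lambda^z(w)\,\gamma_\Lambda^{z'}(w')}{\gamma_\Lambda^z(w')\,\gamma_\Lambda^{z'}(w)}\Bigr|\le2\sum_{i\in\Lambda}\mathbf 1_{w_i\ne w'_i}\,\delta_{q-i}+2\sum_{i<t}\mathbf 1_{z_i\ne z'_i}\,\delta_{t-1-i}. \tag{4.1}$$

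If $x$ and $y$ agree outside a finite set $F$, put $\Delta(x,y)=\log(\gamma_F^x(x_F)/\gamma_F^x(y_F))$. By consistency this does not depend on $F$, and $\Delta(x,y)+\Delta(y,y')=\Delta(x,y')$.

Let $u,u'\in A^{(-\infty,q]}$ differ at finitely many sites, and let $v,v'\in A^{(q,\infty)}$. Changing $u$ to $u'$ one site at a time gives
$$|\Delta(uv,u'v)-\Delta(uv',u'v')|\le2\sum_{i\le q}\mathbf 1_{u_i\ne u_i'}\,\delta_{q-i}.$$
This bounds the effect of changing $z$ to $z'$ on the right of $\Lambda$.

If $v,v'$ also differ at finitely many sites, the left side equals $|\Delta(uv,uv')-\Delta(u'v,u'v')|$. By continuity, the bound on this last expression extends to arbitrary $u,u'$. With $t-1$ in place of $q$, it bounds the effect of changing $z$ to $z'$ on the left of $\Lambda$. This proves (4.1).

### The associated potential

For a specification we always use the continuous potential
$$\varphi(x)=\Delta(o_{<0}\,x_{\ge0},\ o_{\le0}\,x_{>0}),$$
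where $o$ also denotes the constant configuration. Then $S_n\varphi(x)=\Delta(o_{<0}x_{\ge0},\,o_{<n}x_{\ge n})$. Hence $\pi_n=\gamma_n^o$, and $B_n\le2V_n$ by (4.1).

For every $z$ and every integer $M\ge1$,
$$|\log(\gamma_n^z/\pi_n)|\le2\,(n\delta_M^-+V_M+V_n). \tag{4.2}$$
Indeed, replacing $z$ by $o$ on $(-\infty,-M)$ changes $\log(\gamma_n^z(w)/\gamma_n^z(w'))$ by at most $2n\delta_M^-$, and (4.1) handles the remaining sites. This bounds the oscillation of $\log(\gamma_n^z/\pi_n)$. Since both measures are probabilities, it also bounds the absolute value.

With $M=n$, the bound (4.2) is $o(n)$. So any $T$-invariant Gibbs state $\mu$ has $D(\mu_n\|\pi_n)=o(n)$, which says that $\mu$ is an equilibrium state for $\varphi$.

Let $p$ be a pair on $[0,N)$ and let $Q\subset[0,N)$ be an interval. Take the $\nu$-average of the relative entropy between the conditional laws of $\nu$ and of $\pi_N$ on $Q$, given the coordinates to the left of $Q$. Add the same quantity for $\nu'$, and call the sum $D_Q^*$. These numbers are nonnegative and additive over adjacent intervals, and $D^*_{[0,N)}=D^*(p)$.

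Suppose that $Q$ has $\ell$ sites and is an optimally coupled part in a left-to-right sequential coupling. The conditional laws of $\pi_N$ on $Q$ are mixtures of the measures $\gamma_Q^z$, so any two of them are within $W$-distance $\ell\kappa_\ell$. By the triangle, Pinsker and Jensen inequalities,
$$\mathbb E\,d(X_Q,X'_Q)\le\ell\Bigl(\kappa_\ell+\sqrt{D_Q^*}\Bigr). \tag{4.3}$$

**Lemma 6.** $\theta=\kappa$.

*Proof.* By (2.4) and (4.2), $\limsup_n\kappa_n\le\psi(\lambda)$ for each $\lambda$. So $\kappa\le\theta$.

Conversely, let $\ell$ divide $N$. Sum (4.3) over consecutive blocks of $\ell$ sites, using $\ell\sqrt x\le\lambda x+\ell^2/(4\lambda)$. This gives $a_N(\lambda)/N\le\kappa_\ell+\ell/(4\lambda)$. Hence $\theta\le\kappa_\ell$ for every $\ell$. $\square$

**Lemma 7.** *In the many-cut construction, for every $n\ge1$,*
$$\frac{\mathbb E\,\mathcal E}L\le2km\,\delta_n+V_n\Bigl(\frac am+\frac{(r+1)\lambda D(p)}N\Bigr)+(V_m+\ell\delta_0)\Bigl(\kappa_\ell+\sqrt{\frac{mD^*(p)}N}\Bigr).$$

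*Proof. Step 1: a deterministic bound.* For $\eta\in\{\pm1\}^s$, let $F(\eta)$ be the value of $U$ on the word that equals $X$ on $\Pi_j$ if $\eta_j=1$, and $X'$ on $\Pi_j$ if $\eta_j=-1$. Group the terms of the Fourier–Walsh expansion of $F$ by their smallest index:
$$F(\eta)=\bar F+\sum_{j=1}^s\eta_j\,h_j(\eta_{j+1},\dots,\eta_s).$$
Here $2h_j$ is the average over $\eta_{<j}$ of $F(\eta_{<j},1,\eta_{>j})-F(\eta_{<j},-1,\eta_{>j})$.

The function $h_s$ is constant. For $j<s$, apply (4.1) with $\Lambda=\Pi_j$ and equal left boundary conditions. It gives
$$\operatorname{osc}h_j\le e_j:=\sum_{i\in\Pi_j}\mathbf 1_{X_i\ne X_i'}\,\delta_{\max\Pi_j-i}.$$
Thus $|F(\eta)+F(-\eta)-2\bar F|\le\sum_{j<s}e_j$ for every $\eta$. Taking $\eta$ constant and then alternating, we obtain
$$\mathcal E\le2\sum_{j<s}e_j .$$

For $u\ge1$, put $w_u=\delta_{um}$ if $um\le n$, and $w_u=0$ otherwise. This sequence is nonincreasing, and $\sum_uw_u\le V_n/m$. For a cell $e$, let $w(e)=w_u$ if the first cut cell strictly to its right is $u$ cells away. Let $w(e)=0$ if there is no such cut cell. Then
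$$\sum_{j<s}e_j\le N\delta_n+\sum_{e\text{ not cut}}w(e)d_e+\sum_{c\text{ cut}}\ \sum_{i\in c}\mathbf 1_{X_i\ne X'_i}\,\delta_{\max c-i}. \tag{4.4}$$

*Step 2: cells that are not cut.* For every cell $e$,
$$\mathbb E\,w(e)\le\frac1{2k}\sum_uw_u\le\frac{V_n}{2km}.$$

Let $Q$ be a $K$-adic interval in a superblock. Let $D_Q$ be the expectation, given the skeleton, of $D$ evaluated at the pair of conditional laws on $Q$ given the coordinates to its left. This number depends only on $p$ and $Q$, and not on the skeleton. By (2.2), the $D_Q$ sum to $D(p)$ in each generation.

Given the skeleton, the cells that are not cut are partitioned into optimally coupled $K$-adic intervals $Q$. On such an interval, $w$ is largest at the last cell $e_Q$. By Lemma 1(c), the conditional expected contribution of $Q$ is at most
$$a\sum_{e\subset Q}w(e)+\lambda D_Q\,w(e_Q).$$
Sum the first term over the intervals used and the second over all $K$-adic intervals, and then average over the skeleton. The middle term of (4.4) therefore has expectation at most
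$$\bigl(aLk+(r+1)\lambda D(p)\bigr)\frac{V_n}{2km}.$$

*Step 3: cut cells.* We have $\ell\sum_{0\le u<m/\ell}\delta_{u\ell}\le V_m+\ell\delta_0$. By (4.3), given the skeleton, a cut cell $c$ contributes at most $(V_m+\ell\delta_0)(\kappa_\ell+\sqrt{D_c^*})$ in expectation.

There are $Lk=N/m$ cells, each cut with probability $1/(2k)$, and the sum of $D_c^*$ over all cells is $D^*(p)$. By Jensen's inequality, the last term of (4.4) has expectation at most
$$\frac L2\,(V_m+\ell\delta_0)\Bigl(\kappa_\ell+\sqrt{mD^*(p)/N}\Bigr).$$
Adding the three contributions and multiplying by $2/L$ proves the lemma. $\square$

## 5. Entropy against energy

For $K\ge9$ put $c_K=1-\dfrac{\log3}{\log K}-\dfrac2K$. Then $c_K>0$, and $c_K\to1$ as $K\to\infty$.

**Proposition 8.** *Fix $K\ge9$ and $0<\rho<1$. Let $\mathcal N$ be an infinite set of integers $n\ge2$ along which*
$$B_n=O(\log n),\qquad\psi(n^\rho)\ge(\log n)^{-3},\qquad\psi(n)\ge(1-K^{-3})\,\psi(n^\rho). \tag{5.1}$$

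(a) *Then $\displaystyle\liminf_{n\in\mathcal N}\frac{B_n}{\log n}\ge(1-\rho)c_K$.*

(b) *If $\varphi$ comes from a specification with $\bar b=\limsup V_n/\log n<\infty$, then*
$$\theta\Bigl(\liminf_{n\in\mathcal N}\frac{V_n}{\log n}+\rho\bar b\Bigr)\ge(1-\rho)c_K .$$

*Proof.* Fix $\ell\ge1$ and $0<\varepsilon<(1-\rho)/2$. For large $n\in\mathcal N$ put
$$\lambda=n^\rho,\qquad m=\ell\lceil n^{\rho+\varepsilon}\rceil,$$
and let $k=K^r$ be the largest power of $K$ not exceeding $n^{1-\rho-2\varepsilon}$. Then $km=O(n^{1-\varepsilon})$ and $B_m\le B_n=O(\log n)$. Choose $L\ge n$ so large that $N=Lkm$ satisfies $4nB_N/N\le1/n$.

Let $p$ attain the maximum defining $a_N(n)$, so that $W(p)-nD^*(p)=a_N(n)\ge0$. By (2.3),
$$D^*(p)\le N/n,\qquad W(p)/N\ge\psi(n)-1/n .$$

Apply the many-cut construction to $p$, with the parameters $m$ and $\lambda$. By (2.1) and (2.3),
$$\frac{\lambda D(p)}N\le\frac\lambda n+\frac{4\lambda B_m}m=O(n^{-\varepsilon}\log n),\qquad\frac am=\psi(\lambda)+O(n^{-\varepsilon}\log n). \tag{5.2}$$
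By (5.1), it follows that $a>0$ for large $n$, and that
$$R(p)/N\le K^{-3}\psi(\lambda)+O(n^{-\varepsilon}\log n).$$
Since $\psi(\lambda)\ge(\log n)^{-3}$, while $1/k$ and $\lambda/m$ are polynomially small, we get $\bar\xi\le2K^{-3}+o(1)$.

Also $r\log K=(1-\rho-2\varepsilon)\log n+O(1)$ and $D^*(p)/L\le km/n=o(1)$. Lemma 5 and (3.3) now give
$$\mathbb E\,\mathcal E/L\ge\bigl((1-\rho-2\varepsilon)c_K-o(1)\bigr)\log n. \tag{5.3}$$

By (3.4), $\mathbb E\,\mathcal E/L\le(1+o(1))B_n$. Letting $\varepsilon\to0$ proves (a).

For (b), note that $\delta_n\le V_n/n$ and $r=O(\log n)$. Lemma 7 and (5.2) give
$$\mathbb E\,\mathcal E/L\le\theta V_n+\kappa_\ell\,\bar b\,(\rho+\varepsilon)\log n+o(\log n).$$
Compare this with (5.3), let $\varepsilon\to0$, and take the infimum over $\ell$. By Lemma 6, $\inf_\ell\kappa_\ell=\theta$, and (b) follows. $\square$

**Proof of Theorem B.** Let $\mathcal N$ be a sequence realising $\liminf B_n/\log n$. If $\theta>0$, then for any $K$ and $\rho$, condition (5.1) holds for all large $n\in\mathcal N$. Letting $K\to\infty$ and $\rho\to0$ in Proposition 8(a) gives $\liminf B_n/\log n\ge1$, a contradiction. So $\theta=0$, and Lemma 3 applies. $\square$

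## 6. Proof of Theorem A

Recall that $B_n\le2V_n=O(\log n)$. Suppose $\theta>0$. Apply Proposition 8(b) along a sequence realising $b$, and let $K\to\infty$ and $\rho\to0$. This gives $b\theta\ge1$, which contradicts $b\kappa<1$ by Lemma 6. Hence $\kappa=\theta=0$.

Invariant Gibbs states exist, and they are equilibrium states for $\varphi$. By Lemma 3 there is exactly one, say $\mu$, and it is Bernoulli. The remaining assertions need a rate of decay for $\psi$.

**Lemma 9.** $\psi(\lambda)=O((\log\lambda)^{-3})$ *as $\lambda\to\infty$.*

*Proof.* Take $K=9$, and choose $\rho<1$ with $\rho^3>1-9^{-3}$. Since $\theta=0$, the conclusion of Proposition 8(b) is impossible. So for every large integer $n$, one of the last two conditions in (5.1) fails.

Put $\Psi(n)=\psi(n)(\log n)^3$. If the second condition fails, then $\Psi(n)\le1$. If the third fails, then $\psi(n)\le(1-9^{-3})\psi(\lfloor n^\rho\rfloor)$. By the choice of $\rho$, this gives $\Psi(n)\le\Psi(\lfloor n^\rho\rfloor)$ for large $n$. By induction $\Psi$ is bounded, and monotonicity of $\psi$ completes the proof. $\square$

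For an interval $Q$ of $n$ sites, let $\pi_Q$ be the translate of $\pi_n$ to $Q$. For a probability measure $\sigma$ on $\Omega$, put
$$\zeta_Q(\sigma)=\frac1n\int W(\gamma_Q^z,\pi_Q)\,d\sigma(z).$$
Fix $C<\infty$ and $0<c'\le1$. Applying (2.4) with $\lambda=n^{c'/2}$, and then Lemma 9, we get
$$\int D(\gamma_Q^z\|\pi_Q)\,d\sigma\le Cn^{1-c'}\quad\Longrightarrow\quad\zeta_Q(\sigma)\le C'(\log2n)^{-3}, \tag{6.1}$$
where $C'$ does not depend on $Q$ or $\sigma$.

The intervals $Q_j(v)=\{i:2^j-1\le v-i<2^{j+1}-1\}$, for $j\ge0$, have $2^j$ sites and partition $(-\infty,v]$.

**Lemma 10.** *Let $\Lambda=[t,q]$ have $2^J-1$ sites. Suppose that $\sigma$ and $\sigma'$ satisfy the Gibbs (DLR) equations for all finite subsets of $(-\infty,q]$. Then*
$$D(\sigma_\Lambda\|\sigma'_\Lambda)\le2\sum_{v\in\{t-1,\,q\}}\ \sum_{j\ge0}V_{2^j}\bigl(\zeta_{Q_j(v)}(\sigma)+\zeta_{Q_j(v)}(\sigma')\bigr).$$

*Proof.* Let $(z,z')$ be a coupling of $\sigma$ and $\sigma'$. To *resample* an interval $Q\subset(-\infty,q]$ is to replace $(z_Q,z'_Q)$ by a sample from the optimal coupling of $\gamma_Q^z$ and $\gamma_Q^{z'}$. This preserves both marginals. Afterwards, the expected number of disagreements in $Q$ is at most $|Q|(\zeta_Q(\sigma)+\zeta_Q(\sigma'))$.

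Start from any coupling, and resample $Q_0(t-1),Q_1(t-1),\dots$ in turn. Each site changes at most once, so there is a limit, which is again a coupling of $\sigma$ and $\sigma'$. Next resample $\Lambda$. Finally resample $Q_0(q),\dots,Q_{J-1}(q)$, which partition $\Lambda$.

In the resulting coupling, given both configurations outside $\Lambda$, we have $z_\Lambda\sim\gamma_\Lambda^z$ and $z'_\Lambda\sim\gamma_\Lambda^{z'}$. By convexity and nonnegativity of relative entropy,
$$D(\sigma_\Lambda\|\sigma'_\Lambda)\le\mathbb E\bigl[D(\gamma_\Lambda^z\|\gamma_\Lambda^{z'})+D(\gamma_\Lambda^{z'}\|\gamma_\Lambda^z)\bigr]=\mathbb E\log\frac{\gamma_\Lambda^z(z_\Lambda)\,\gamma_\Lambda^{z'}(z'_\Lambda)}{\gamma_\Lambda^z(z'_\Lambda)\,\gamma_\Lambda^{z'}(z_\Lambda)}.$$
Now apply (4.1), using $\delta_{v-i}\le\delta_{2^j-1}\le2^{-j}V_{2^j}$ for $i\in Q_j(v)$. $\square$

Since $V_{2^j}=O(j+1)$, the bound in Lemma 10 is finite and independent of $\Lambda$ whenever the conclusion of (6.1) holds for all $Q$.

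**Proof of (1).** The conditional law $\mu_n^z$ given $z_{<0}$ is a mixture of measures $\gamma_n^{z'}$ with $z'_{<0}=z_{<0}$. So $\gamma_n^z\le e^{2V_n}\mu_n^z$ by (4.1). Together with (2.5), this gives
$$\int D(\gamma_n^z\|\pi_n)\,d\mu=\int\log\frac{\gamma_n^z(z_{[0,n)})}{\pi_n(z_{[0,n)})}\,d\mu(z)\le2V_n+2B_n=O(\log n).$$
Thus (6.1) applies to $\mu$.

Let $\mu^{(y)}$ be $\mu$ conditioned on $x_{>0}=y$. For almost every $y$, it satisfies the Gibbs equations in $(-\infty,0]$. Apply Lemma 10 to $\mu^{(y)}$ and $\mu$, with $q=0$, and integrate over $y$. Since $\zeta_Q$ is linear in the measure, $\mathbf I(x_\Lambda;x_{>0})$ is bounded uniformly in $J$. Therefore $\mathbf I(x_{\le0};x_{>0})<\infty$.

In particular, $\mu$ has a density $F(x_{\le0},x_{>0})$ with respect to the product of its two half-line marginals. Since $\mu$ is Bernoulli, its future tail field is trivial. For almost every fixed $x_{\le0}$, the reverse martingale theorem shows that the conditional expectation of $F(x_{\le0},\cdot)$ given $x_{>g}$ tends to $1$ in $L^1$ as $g\to\infty$.

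Integrating over $x_{\le0}$, we see that the total variation distance between the law of $(x_{\le0},x_{>g})$ and the product of its marginals tends to $0$. This is the weak Bernoulli property.

**Proof of (2).** Take $M=\lceil e^{\sqrt n}\rceil$ in (4.2). This gives
$$\sup_zD(\gamma_n^z\|\pi_n)=O\bigl(n^{1-c/2}+\sqrt n\bigr).$$
So (6.1) applies to every probability measure on $\Omega$.

By Lemma 10, any two Gibbs states $\sigma,\sigma'$ have $D(\sigma_\Lambda\|\sigma'_\Lambda)$ bounded along a sequence of intervals increasing to $\mathbb Z$. Hence $\sigma\ll\sigma'$. Distinct extremal Gibbs states are mutually singular [G, Chapter 7]. So the compact convex set of Gibbs states has only one extreme point, and it is therefore a single point. $\square$

## 7. The corollaries and sharpness

**Proof of Corollary 1.** Any weight satisfies $\delta_n\le\log r_{(-\infty,n]}(f)$ and $\delta_n^-\le\log r_{[-n,\infty)}(f)$. Apply Theorem A. $\square$

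**Proof of Corollary 2.** By shift invariance, $\tau_1=\sum_{\min\Lambda=0}(|\Lambda|-1)\operatorname{osc}\Phi_\Lambda$. Hence
$$\sum_{\Lambda\ni0}\operatorname{osc}\Phi_\Lambda\le\operatorname{osc}\Phi_{\{0\}}+2\tau_1<\infty,$$
so $\Phi$ defines a positive continuous specification. It satisfies $\delta_n\le\tau_{n+1}$, and so $\limsup V_n/\log n\le1$.

For every $j\ge1$,
$$\delta_n^-\le\sum_{\Lambda\ni0,\ \min\Lambda<-n}\operatorname{osc}\Phi_\Lambda\le\tau_j+j\tau_n .$$
Indeed, the sets with $\max\Lambda\ge j$ contribute at most $\tau_j$. For each fixed value of $\max\Lambda$ in $[0,j)$, translating the sets so that their minimum is $0$ shows that they contribute at most $\tau_n$.

Since $\tau_n$ is nonincreasing, $\tau_n=O(n^{-1}\log n)$. Taking $j=\lceil\sqrt n\rceil$ gives $\delta_n^-=O(n^{-1/2}\log n)$. Both parts of Theorem A therefore apply. $\square$

**Sharpness of Theorem A and the corollaries.** Consider the Ising interaction $\Phi_{\{i,j\}}(x)=-\frac\beta2J(|i-j|)x_ix_j$, with $J(n)=n^{-2}$ for $n\ge2$. For every $\beta>1$ and all sufficiently large $J(1)$, it has positive spontaneous magnetisation ([IN]; see also [DGT]). It then has two distinct invariant Gibbs states.

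For the weight $f(x)=\exp\bigl(\frac\beta2x_0\sum_{j\ne0}J(|j|)x_j\bigr)$, we have
$$\delta_n=\delta_n^-=\tau_{n+1}=\log r_{(-\infty,n]}(f)=\beta/n+O(n^{-2}).$$
So the constant $1$ cannot be increased in the condition $b\le1$, in Corollary 1, or in Corollary 2.

**Sharpness of Theorem B.** We use a symmetric version of Hofbauer's example [Ho]. Let $A=\{0,1\}$. Put $t_j=1/j+2/(j\log j)$ for $j\ge2$, and $s_j=t_1+\dots+t_j$. Then $s_j=\log j+2\log\log j+O(1)$. Choose $t_1\ge t_2$ so large that $\sum_je^{-s_j}\le1$.

Set $\varphi(x)=-t_j$ if $x_0=\dots=x_{j-1}\ne x_j$, and $\varphi(x)=0$ if $x_{\ge0}$ is constant. If $x$ and $y$ agree on $[0,j)$, then $|\varphi(x)-\varphi(y)|\le t_j$. So $\varphi$ is continuous, and $B_n\le s_n=(1+o(1))\log n$.

Decompose a word of length $n$ into maximal constant runs. Each run other than the last contributes $-s_j$ to $U$, where $j$ is its length. The last run contributes at most $0$.

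Since $\sum_je^{-s_j}\le1$, the sum of $\prod_ie^{-s_{j_i}}$ over the compositions $(j_i)$ of any fixed integer is at most $1$. Hence $Z_n\le2n$ and $P\le0$. The point masses at the two constant sequences are therefore both equilibrium states. So "$<1$" cannot be replaced by "$\le1$" in Theorem B.
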